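\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mr}{\mathring}
\newcommand{\pt}{\partial_t}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Weak solutions to the Vlasov--Yang--Mills system]{Existence of Global Weak Solutions to the\\ Vlasov--Yang--Mills System in All Space Dimensions}
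\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Vlasov--Yang--Mills system, the classical kinetic model of a quark--gluon plasma, has global weak solutions for large data of finite energy. The result holds for every compact gauge group and in every space dimension $d\ge2$. The solutions obey the Gauss law and the energy inequality, and they conserve the number of particles. In the absence of particles we obtain global finite-energy weak solutions of the hyperbolic Yang--Mills equations in the energy-supercritical dimensions $d\ge5$; these coincide with the classical solution for as long as it exists. The proof uses a single gauge-covariant lattice approximation in which the energy exchanged between particles and field cancels exactly. The main difficulty is that the energy gives no compactness for the gauge potential. We overcome it with test functions adapted to the potential, whose second covariant derivatives are controlled by the energy in any dimension.
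\end{abstract}

\maketitle

\section{\bf Introduction}

Kinetic models of plasmas couple a transport equation for the particles to an evolution equation for the field that they generate. In an ordinary plasma the charge of a particle is a fixed number and the field equations are linear. In a quark--gluon plasma the charge, called color, is a vector in a Lie algebra and rotates as the particle moves, while the field obeys the nonlinear Yang--Mills equations. The resulting Vlasov--Yang--Mills system goes back to Wong \cite{Wong} and Heinz \cite{Heinz}.

For the Vlasov--Maxwell system, global weak solutions with large data were constructed by DiPerna and Lions \cite{DL}. Their argument relies on the linearity of Maxwell's equations. For a non-abelian group the potential itself appears in the equations, multiplied by the field, and the energy does not control its derivatives. This difficulty is present even without particles. It is most serious when $d\ge5$, where smooth Yang--Mills fields can blow up and the energy is too weak to fix a good gauge. We treat both problems in this paper.

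\subsection{Mathematical setup}

Let $d\ge2$ and let $G$ be a compact Lie group, realized as a closed subgroup of $O(N)$, with Lie algebra $\g$. Matrices carry the inner product $\ip{X,Y}=\operatorname{tr}(X^{T}Y)$. We fix a finite, compactly supported Borel measure $\mathrm{d}q$ on $\g$ that is invariant under conjugation by $G$; the usual choice is the invariant measure on an adjoint orbit. A particle with momentum $p\in\R^d$ has energy $p^0=\sqrt{1+|p|^2}$ and velocity $v=p/p^0$.

We work in the temporal gauge. The unknowns are a particle density $f(t,x,p,q)\ge0$ and $\g$-valued functions $A_i(t,x)$, $E_i(t,x)$, where $x\in\R^d$ and $1\le i\le d$. Set
\begin{equation}\label{curv}
B_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],
\end{equation}
and
\[
D_i=\partial_i+[A_i,\cdot\,],\qquad \rho=\int q f\dd p\dd q,\qquad j_i=\int v_i\,q f\dd p\dd q .
\]
The system is
\begin{subequations}\label{VYM}
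\begin{align}
&\mathcal{L}f:=\pt f+\sum_i v_i\big(\partial_if-\ip{[A_i,q],\nabla_qf}\big)+\sum_i\Big\langle q,E_i+\sum_jv_jB_{ij}\Big\rangle\partial_{p_i}f=0,\label{vlasov}\\
&\pt A_i=-E_i,\label{AE}\\
&\pt E_i=\sum_jD_jB_{ij}-j_i,\label{ampere}\\
&\sum_iD_iE_i=\rho.\label{gauss}
\end{align}
\end{subequations}
Its total energy is
\[
\cH=\int p^0f\dd x\dd p\dd q+\frac12\sum_i\|E_i\|_2^2+\frac14\sum_{i,j}\|B_{ij}\|_2^2 .
\]
Quantities at time zero are marked by a ring. We make three assumptions on the data $(\mr f,\mr A,\mr E)$.
\begin{enumerate}[(H1)]
\item $\mr A\in L^2_\loc$, its curvature $\mr B$ lies in $L^2$, and there are potentials in $C_c^\infty$ that converge to $\mr A$ in $L^2_\loc$ and whose curvatures converge to $\mr B$ in $L^2$.
\item $\mr E\in L^2$, $0\le\mr f\in L^\infty$ and $p^0\mr f\in L^1$.
\item The data satisfy the Gauss law \eqref{gauss} in the sense of distributions.
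\end{enumerate}
Condition (H1) holds for every $\mr A\in H^1\cap L^4(\R^d)$, by density of $C_c^\infty$. When $d\le4$ it therefore holds for every $\mr A\in H^1(\R^d)$.

\subsection{Main result}

Our main result is Theorem \ref{thm:main}. It states that, under (H1)--(H3), the system \eqref{VYM} has a weak solution for all $t\ge0$ in the sense of Definition \ref{def:weak}. No smallness or symmetry is assumed. The solution satisfies
\[
A\in C([0,\infty);L^2_\loc),\qquad E,B\in L^\infty(0,\infty;L^2),\qquad 0\le f\le\|\mr f\|_\inf ty,
\]
its energy never exceeds the initial energy, and the number of particles is constant.

The choice $\mr f=0$ gives global finite-energy weak solutions of the hyperbolic Yang--Mills equations in every dimension. By Proposition \ref{prop:ws} these continue classical solutions past their blow-up time. The same compactness argument gives global weak solutions of the Yang--Mills heat flow on $\R^d$ (Theorem \ref{thm:heat}). We make no claim of uniqueness or of energy conservation for general weak solutions.

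\subsection{Mathematical literature}

Choquet-Bruhat and Noutchegueme proved local existence for the Vlasov--Yang--Mills system in the temporal gauge \cite{CBN}, and global existence for small data with massless particles \cite{CBN0}. We know of no global result for general large data with a non-abelian group, even when $d=3$. In the abelian case there are the weak solutions of \cite{DL}; see also \cite{Rein}. Global classical solutions of the one-species relativistic Vlasov--Maxwell system for $d=3$ have recently been announced in \cite{OAI}.

Without particles the case $d=3$ is well understood, through the work of Segal \cite{Segal}, Eardley and Moncrief \cite{EM}, and Klainerman and Machedon \cite{KM}. For $d=4$, Oh and Tataru \cite{OT} proved global well-posedness below the energy threshold. Blow-up occurs for $d=4$ \cite{KST,RR} and in supercritical dimensions \cite{CST}. Shatah \cite{Shatah} constructed global weak wave maps into spheres in all dimensions. To our knowledge, no corresponding theorem was available for the Yang--Mills equations with $d\ge5$. For the heat flow, global existence is known up to dimension four \cite{Rade,Struwe4,Waldron}.

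The standard compactness theorem for connections, due to Uhlenbeck \cite{Uhl}, requires curvature in $L^{m/2}$ in dimension $m$. Petrache and Rivi\`ere \cite{PR} proved, in a supercritical dimension, that a class of $L^2$ connections with $L^2$ curvature is weakly closed modulo gauge; Lemma \ref{lem:curv} below is a statement of the same kind. Chen and Giron \cite{CG} proved weak continuity of the Yang--Mills equations for connections bounded in $L^r$ with $r>2$. The energy provides only the endpoint $r=2$, at which products may concentrate.

Our strategy comes from the paper of Cheng, S\"uli and Tronci \cite{CST17} on a hybrid Vlasov-MHD model. They use one level of approximation, in which the field acting on the particles and the current acting on the field are smoothed by mutually adjoint operators, so that the exchange of energy cancels exactly. They solve the approximate system by Schauder's theorem and conclude by moment bounds and weak compactness. A convolution would destroy gauge covariance, and with it the Gauss law. We therefore carry out their plan on the lattice of Wilson \cite{Wilson} and Kogut and Susskind \cite{KS}, where the smoothing is a covariant average along links. Particles have been coupled to such lattices in numerical work, for example \cite{HM}.

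The additional ingredient is Proposition \ref{prop:test}. It replaces a fixed test function by one that depends on the approximate potential, in the spirit of the oscillating test functions of Murat and Tartar \cite{MT}. It rests on a Bochner identity and on a covariant $L^4$ interpolation inequality of the type used by Leinfelder and Simader \cite{LS}. No gauge is fixed and no Sobolev embedding is used, which is why the dimension plays no role.

The paper is organized as follows. Section \ref{sec:phys} recalls the origin of the model. Section \ref{sec:bal} contains the formal balance laws and a moment bound. In Section \ref{sec:lat} we introduce and solve the lattice system. In Section \ref{sec:lim} we pass to the limit. The appendix records a compactness criterion for step functions.

\section{\bf Colored particles and the origin of the system}\label{sec:phys}

A classical particle of unit mass and color $q\in\g$ moves according to Wong's equations \cite{Wong},
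\[
\dot x=v,\qquad \dot p_i=\Big\langle q,E_i+\sum_jv_jB_{ij}\Big\rangle,\qquad \dot q=-\sum_iv_i[A_i,q].
\]
The second equation is the Lorentz force law, and the third says that color is transported in parallel along the trajectory. This flow preserves the measure $\mathrm{d}x\dd p\dd q$, since $B_{ij}=-B_{ji}$, $v=\nabla_pp^0$ and $\mathrm{d}q$ is invariant. Its Liouville equation is \eqref{vlasov}. Equations \eqref{AE}--\eqref{gauss} are the Yang--Mills equations whose source is the color current of the particles. For $d=3$ and $G=SO(2)$ one recovers the relativistic Vlasov--Maxwell system.

For any map $g=g(x)$ with values in $G$, the system is invariant under the gauge transformation that sends $A_i$ to $gA_ig^{-1}-(\partial_ig)g^{-1}$ and conjugates $E$, $B$ and $q$ by $g$. In particular, the potentials $-(\partial_ig)g^{-1}$ have zero energy, however much they oscillate or concentrate. The energy and \eqref{AE} bound $A$ in $L^2_\loc$. This gives a meaning to the products $[A_i,A_j]$, $[A_j,B_{ij}]$ and $[A_i,E_i]$, but it does not by itself allow one to pass to the limit in them.

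\section{\bf Balance laws and a bound on the moments}\label{sec:bal}

For smooth, decaying solutions the particles and the field exchange energy at the rate $\mathcal{R}=\sum_i\int\ip{E_i,j_i}\dd x$:
\[
\ddt\int p^0f=\mathcal{R},\qquad \ddt\Big(\frac12\sum_i\|E_i\|_2^2+\frac14\sum_{i,j}\|B_{ij}\|_2^2\Big)=-\mathcal{R}.
\]
Multiplying \eqref{vlasov} by $q$ and integrating gives $\pt\rho+\sum_iD_ij_i=0$. Since $\sum_{i,j}D_iD_jB_{ij}=0$, it follows that $\sum_iD_iE_i-\rho$ does not depend on time. These identities are only formal, and we shall not use them directly. Their lattice versions are proved in Lemma \ref{lem:bal}.

The following standard bound holds whether $x$ ranges over $\R^d$ or over a lattice.

\begin{proposition}\label{prop:mom}
If $0\le f\le C_0$ and $\int p^0f\le C_0$, then $\|\rho\|_{1+1/d}+\|j\|_{1+1/d}\le C$, where $C$ depends only on $C_0$, $d$ and the measure $\mathrm{d}q$.
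\end{proposition}

\begin{proof}
Let $e=\int p^0f\dd p\dd q$. Splitting at $|p|=R$ gives $|\rho|+|j|\le C(R^d+e/R)$. The choice $R=e^{1/(d+1)}$ yields $(|\rho|+|j|)^{1+1/d}\le Ce$, which we integrate in $x$.
\end{proof}

\section{\bf The lattice system: existence of solutions by a fixed point argument}\label{sec:lat}

Throughout this section $h>0$ and $L\in h\mathbb{N}$ are fixed, and $x$ ranges over the finite lattice $\Lambda=h\Z^d/2L\Z^d$. Each site has weight $h^d$. We write $(\cdot,\cdot)$ and $\|\cdot\|_r$ for the resulting inner product and norms. The color $q$ ranges over a closed ball $|q|\le q_*$ that contains the support of $\mathrm{d}q$.

\subsection{Definition of the lattice system}

The unknowns are link variables $U_i(t,x)\in G$, electric fields $E_i(t,x)\in\g$, and a density $f(t,x,p,q)$. Let $\pi$ be the orthogonal projection of $\R^{N\times N}$ onto $\g$. It commutes with conjugation by $G$, and $\pi(X^T)=-\pi(X)$. Put
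\[
P_{ij}(x)=U_i(x)\,U_j(x+he_i)\,U_i(x+he_j)^{-1}\,U_j(x)^{-1},
\]
\[
A_i=\frac{U_i-I}{h},\qquad F_{ij}=\frac{P_{ij}-I}{h^2},\qquad B_{ij}=\pi F_{ij}=h^{-2}\pi P_{ij}.
\]
Note that $A_i$ and $F_{ij}$ need not belong to $\g$.

Let $V$ be either $\R^N$ or $\g$. The group acts on $V$ by isometries, namely $U\cdot\Phi=U\Phi$ in the first case and $U\cdot\Phi=U\Phi U^{-1}$ in the second. We define covariant shifts of $V$-valued functions and of phase-space functions by
\[
T_i\Phi(x)=U_i(x)\cdot\Phi(x+he_i),\qquad T_if(x,p,q)=f\big(x+he_i,p,U_i(x)^{-1}qU_i(x)\big).
\]
In each case $T_i$ preserves all $L^r$ norms, and $T_i^*=T_i^{-1}$. The covariant difference and the covariant average are
\[
\sD_i=\frac{T_i-1}{h},\qquad M_i=\frac{1+T_i}{2}.
\]
The following identities are immediate from the definitions:
\begin{equation}\label{ident}
\begin{gathered}
\sD_i^*=-T_i^{-1}\sD_i,\qquad T_iT_j\Phi=P_{ij}\cdot T_jT_i\Phi,\qquad \int q\,T_if\dd q=T_i\int qf\dd q,\\
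B_{ji}=-B_{ij},\qquad P_{ij}\cdot B_{ij}=B_{ij}.
\end{gathered}
\end{equation}

The lattice system is
\begin{subequations}\label{lat}
\begin{align}
&\pt f+K\cdot\nabla_pf=\frac12\sum_i\big[(1-v_i)\sD_if+(1+v_i)\sD_i^*f\big],\label{lat:f}\\
&\pt U_i=-hE_iU_i,\label{lat:U}\\
&\pt E_i=-\sum_j\sD_j^*B_{ij}-J_i,\label{lat:E}
\end{align}
\end{subequations}
where, with $\rho$ and $j$ defined as before,
\begin{equation}\label{KJ}
K_i=\Big\langle q,M_i^*E_i+\sum_jv_jB_{ij}\Big\rangle,\qquad J_i=M_ij_i-\frac h2\sD_i\rho .
\end{equation}
The current is averaged by $M_i$ and the electric field by $M_i^*$. This is the counterpart of the adjoint mollifications in \cite{CST17}. The last term in $J_i$ is the current carried by the numerical diffusion in \eqref{lat:f}.

We consider solutions for which $U$ and $E$ are $C^1$, while $f$, $\pt f$ and $\nabla_pf$ are continuous and $f$ has bounded support in $p$. Since $\nabla_p\cdot K=0$, every smooth $\phi$ then satisfies
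\begin{equation}\label{lat:weak}
\ddt\int f\phi=\int f\Big(\pt\phi+K\cdot\nabla_p\phi+\frac12\sum_i\big[(1+v_i)\sD_i\phi+(1-v_i)\sD_i^*\phi\big]\Big).
\end{equation}

\subsection{The Gauss law and the energy balance}

Define the Gauss residual and the lattice energy by
\[
\cC=-\sum_i\sD_i^*E_i-\rho,\qquad \cH_h=\int p^0f+\frac12\sum_i\|E_i\|_2^2+\frac14\sum_{i,j}\|F_{ij}\|_2^2 .
\]

\begin{lemma}\label{lem:bal}
Equation \eqref{lat:U} alone implies
\begin{equation}\label{mag}
\ddt\,\frac14\sum_{i,j}\|F_{ij}\|_2^2=\sum_{i,j}(E_i,\sD_j^*B_{ij}).
\end{equation}
For a solution of \eqref{lat}, the mass $\int f$ and the function $\cC$ do not depend on $t$, and
\begin{equation}\label{lat:en}
\ddt\cH_h=-\frac h2\|\rho\|_2^2-\frac h2(\cC,\rho)\le\frac h8\|\cC\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lat:U}, we have $\pt P_{ij}=XP_{ij}$ with
\[
X=-h\big[E_i+T_iE_j-P_{ij}\cdot(E_j+T_jE_i)\big]\in\g .
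\]
Since $|F_{ij}|^2=2h^{-4}(N-\operatorname{tr}P_{ij})$ and $P_{ij}\cdot B_{ij}=B_{ij}$, it follows that
\[
\pt\tfrac12|F_{ij}|^2=h^{-4}\ip{X,P_{ij}}=h^{-2}\ip{X,B_{ij}}=\ip{\sD_jE_i-\sD_iE_j,B_{ij}} .
\]
Summation gives \eqref{mag}.

Mass conservation is \eqref{lat:weak} with $\phi=1$. Because $\sD_i=-\sD_i^*T_i$, the right-hand side of \eqref{lat:f} equals
\[
\sum_i\sD_i^*\Big[\frac{1+v_i}2f-\frac{1-v_i}2T_if\Big].
\]
Multiplying by $q$ and integrating in $(p,q)$, we obtain $\pt\rho=\sum_i\sD_i^*J_i$. Next, $\pt(U_i^{-1}E_iU_i)=U_i^{-1}(\pt E_i)U_i$ by \eqref{lat:U}, and so $\pt\sD_i^*E_i=\sD_i^*\pt E_i$. Hence $\pt\cC=\sum_{i,j}\sD_i^*\sD_j^*B_{ij}$. This vanishes, since \eqref{ident} gives, for every $\g$-valued $\Psi$,
\[
\sum_{i,j}(B_{ij},\sD_j\sD_i\Psi)=-\frac1{2h^2}\sum_{i,j}\big(B_{ij},P_{ij}\cdot T_jT_i\Psi-T_jT_i\Psi\big)=0 .
\]

Finally, \eqref{lat:weak} with $\phi=p^0$ shows that the particles gain energy at the rate $\sum_i(j_i,M_i^*E_i)$. By \eqref{lat:E} and \eqref{mag}, the field gains energy at the rate
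\[
-\sum_i(E_i,J_i)=-\sum_i(E_i,M_ij_i)+\frac h2\sum_i(\sD_i^*E_i,\rho).
\]
The exchange terms cancel, and $\sum_i\sD_i^*E_i=-\rho-\cC$. This proves \eqref{lat:en}.
\end{proof}

\subsection{Solution of the lattice system}

\begin{theorem}\label{thm:lat}
Let $T>0$. For any $U(0)$ and $E(0)$, and any smooth $f(0)\ge0$ with bounded support, the system \eqref{lat} has a solution on $[0,T]$ with $0\le f\le\|f(0)\|_\infty$.
\end{theorem}

\begin{proof}
Let $R=2q_*h^{-d}\int f(0)$. Let $\mathcal{K}$ be the closed convex set of continuous $\g$-valued functions $J_i(t,x)$ on $[0,T]\times\Lambda$ with $|J_i|\le R$.

Given $J\in\mathcal{K}$, we first solve the ordinary differential equations \eqref{lat:U}, \eqref{lat:E}. The solution remains in $G$ and exists on $[0,T]$, because $|B_{ij}|\le Ch^{-2}$. It is bounded uniformly over $\mathcal{K}$ and depends continuously on $J$.

With these fields, \eqref{lat:f} is the linear equation
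\[
\pt f+K\cdot\nabla_pf+\frac dhf=\frac1{2h}\sum_i\big[(1-v_i)T_if+(1+v_i)T_i^{-1}f\big].
\]
The force $K$ and its $p$-derivatives are bounded and continuous. We solve the equation by iterating Duhamel's formula along the characteristics $\dot p=K$. The coefficients on the right are nonnegative and add up to $d/h$, so $0\le f\le\|f(0)\|_\infty$. The iteration converges uniformly over $\mathcal{K}$, so $f$ depends continuously on $J$. The support of $f$ is bounded uniformly over $\mathcal{K}$, and so are $\nabla_pf$ and $\pt f$, by Gronwall's inequality. The mass is conserved.

Define a new current $J'$ from $f$ and $U$ by \eqref{KJ}. Then
\[
J_i'=\int q\Big[\frac{1+v_i}2f-\frac{1-v_i}2T_if\Big]\dd p\dd q,
\]
so $|J_i'|\le R$, and $J'$ is Lipschitz in $t$ uniformly over $\mathcal{K}$. Thus $J\mapsto J'$ is a continuous map of $\mathcal{K}$ into a compact subset of $\mathcal{K}$. Schauder's theorem gives a fixed point, which solves \eqref{lat}.
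\end{proof}

\section{\bf Proof of the main result: existence of global weak solutions}\label{sec:lim}

Assume (H1)--(H3). We identify a function on $\Lambda$ with a step function on $[-L,L)^d$, constant on the cells of the lattice, and we extend $A$, $E$, $F$ and $f$ by zero outside this cube. Smooth test functions are evaluated at lattice points.

Choose $C_c^\infty$ approximations of the data as follows: those of $\mr A$ as in (H1), those of $\mr E$ in $L^2$, and those of $\mr f$ in $L^1(p^0\dd x\dd p\dd q)$ with values in $[0,\|\mr f\|_\infty]$. Let $(a,e,\varphi)$ be the $n$-th approximation. Take an integer $L\ge n$ such that the spatial supports lie in $(-L+1,L-1)^d$, and set
\[
U_i(0,x)=\exp(ha_i(x)),\qquad E_i(0,x)=e_i(x),\qquad f(0,x,p,q)=\varphi(x,p,q).
\]
Let $h\to0$ with $n$ fixed. By Taylor's formula, $A(0)$ and $F(0)$ converge uniformly to $a$ and its curvature, and $\|\cC\|_2$ remains bounded. We can therefore choose $h=h_n\to0$ so that the lattice data, now marked by $n$, satisfy
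\begin{equation}\label{data}
\begin{gathered}
A^n(0)\to\mr A\ \text{ in }L^2_\loc,\qquad \big(E^n(0),F^n(0)\big)\to(\mr E,\mr B)\ \text{ in }L^2,\\
p^0f^n(0)\to p^0\mr f\ \text{ in }L^1,\qquad nh_n\|\cC^n\|_2^2\to0 .
\end{gathered}
\end{equation}

Let $(f^n,U^n,E^n)$ be a solution on $[0,n]$ given by Theorem \ref{thm:lat}. Lemma \ref{lem:bal} and Proposition \ref{prop:mom} give, uniformly on $[0,n]$,
\begin{equation}\label{bounds}
\cH_{h_n}(t)\le\mr\cH+o(1),\qquad 0\le f^n\le\|\mr f\|_\infty,\qquad \|(\rho^n,j^n,J^n)(t)\|_{1+1/d}\le C .
\end{equation}
From now on constants do not depend on $n$, and subsequences are not relabeled.

\subsection{Adapted test functions and the limit of the curvature}\label{ss:field}

This subsection uses only \eqref{lat:U}, the convergence of $A^n(0)$, and the bound
\begin{equation}\label{EF}
\int_0^T\big(\|E^n\|_2^2+\|F^n\|_2^2\big)\dd t\le C_T\qquad\text{for every }T>0 .
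\end{equation}

Since $\pt A_i^n=-E_i^nU_i^n$, the sequence $A^n$ is bounded in $L^\infty(0,T;L^2_\loc)$. The bounded matrices $U_i^n-I=h_nA_i^n$ therefore tend to zero in $L^r_\loc$ for every $r<\infty$. Along a subsequence, $A^n$, $E^n$ and $F^n$ converge weakly in $L^2_\loc([0,\infty)\times\R^d)$ to limits $A$, $E$ and $F$, and
\begin{equation}\label{Alim}
A(t)=\mr A-\int_0^tE\dd s .
\end{equation}
In particular $A$ takes values in $\g$. The convergence of $U^n$ also shows, by H\"older's inequality, that
\begin{equation}\label{shift}
\Phi^n\wto\Phi\ \text{ in }L^r_\loc,\ 1<r<\infty,\qquad\text{implies}\qquad T_i^{\pm1}\Phi^n\wto\Phi\ \text{ in }L^r_\loc .
\end{equation}

For $\R^N$-valued functions write $D_i\Phi=\partial_i\Phi+A_i\Phi$. In both cases put $D_0=\sD_0=\pt$; Greek indices run from $0$ to $d$. If $\partial_i^h$ is the ordinary forward difference quotient, then
\begin{equation}\label{split}
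\sD_i\Phi=\partial_i^h\Phi+\sA_i^n\,\Phi(\cdot+he_i).
\end{equation}
Here $\sA_i^n\Phi=A_i^n\Phi$ if $V=\R^N$, and $\sA_i^n\Phi=[A_i^n,\Phi](U_i^n)^{-1}$ if $V=\g$. Thus $|\sA^n_i|\le C|A_i^n|$, and $\sA_i^n$ converges weakly in $L^2_\loc$ to the action of $A_i$. Consequently,
\begin{equation}\label{distr}
\Phi^n\to\Phi\ \text{ strongly in }L^2_\loc\qquad\text{implies}\qquad \sD_\alpha\Phi^n\to D_\alpha\Phi\ \text{ in distributions.}
\end{equation}
The same holds for the operators $\mr\sD_i$ and $\mr D_i$ built from $U^n(0)$ and $\mr A$.

Fix a cylinder $\Omega=(0,T)\times\{|x|<R\}$, a vector $a\in V$, and a cutoff $\zeta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $\{|x|\le R+1\}$. Extend $U^n$ from $[0,T]$ to the circle $S=\R/2T\Z$ as an even function of $t$, and extend $E^n$ as an odd function. Then $U^n$ is Lipschitz on $S$ and \eqref{lat:U} holds almost everywhere. For $0<\delta<1$, let $\Phi^n_\delta$ be the minimizer of
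\begin{equation}\label{min}
\|\Phi-\zeta a\|_2^2+\delta\sum_\alpha\|\sD_\alpha\Phi\|_2^2
\end{equation}
among $V$-valued functions on $S\times\Lambda$ that are $H^1$ in $t$. In \eqref{min} and in the next lemma, norms and inner products are taken over $S\times\Lambda$.

\begin{lemma}\label{lem:bochner}
There are constants $C$, independent of $n$ and $\delta$, and $C_\delta$, independent of $n$, such that $\Phi=\Phi_\delta^n$ satisfies
\begin{gather}
|\Phi|\le|a|,\qquad \|\Phi-\zeta a\|_2\le C\delta^{1/2},\qquad \|\sD_\alpha\Phi\|_2\le C,\label{first}\\
\|\sD_\alpha\Phi\|_4+\|\sD_\beta\sD_\alpha\Phi\|_2\le C_\delta .\label{second}
\end{gather}
\end{lemma}

\begin{proof}
The Euler--Lagrange equation is
\begin{equation}\label{EL}
\Phi+\delta\mathsf{L}\Phi=\zeta a,\qquad \mathsf{L}=\sum_\alpha\sD_\alpha^*\sD_\alpha=-\pt^2+h^{-2}\sum_i(2-T_i-T_i^{-1}).
\end{equation}
This is a linear system of ordinary differential equations with Lipschitz coefficients. Hence $\pt^2\Phi$ is Lipschitz, which justifies the integrations by parts below.

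At a maximum point of $|\Phi|$ we have $\ip{\Phi,\pt^2\Phi}\le0$ and $|T_i^{\pm1}\Phi|\le|\Phi|$. So $\ip{\Phi,\mathsf{L}\Phi}\ge0$ at that point, and \eqref{EL} gives $|\Phi|\le|a|$. By \eqref{split} and the local bound on $A^n$, we have $\|\sD_\alpha(\zeta a)\|_2\le C$. Comparison with $\zeta a$ in \eqref{min} completes the proof of \eqref{first}. It also follows from \eqref{EL} that $\|\mathsf{L}\Phi\|_2^2\le C/\delta$.

Let $X^2=\sum_{\alpha,\beta}\|\sD_\beta\sD_\alpha\Phi\|_2^2$. We first prove the interpolation inequality
\begin{equation}\label{GN}
\|\sD_\alpha\Phi\|_4^2\le6\|\Phi\|_\infty X .
\end{equation}
Put $W=\sD_\alpha\Phi$. For $\alpha=i\ge1$ we have $T_i(|W|^2W)=|T_iW|^2T_iW$, and hence
\[
|\sD_i(|W|^2W)|\le3\big(|W|^2+|T_iW|^2\big)|\sD_iW| .
\]
For $\alpha=0$ the same bound holds with $W$ in place of $T_iW$. The functions $\sD_\alpha^*Y$ and $\sD_\alpha Y$ have the same $L^1$ norm for every $Y$, so
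\[
\|W\|_4^4=\big(\Phi,\sD_\alpha^*(|W|^2W)\big)\le6\|\Phi\|_\infty\|W\|_4^2\|\sD_\alpha W\|_2 .
\]
This is \eqref{GN}.

Next we estimate commutators. By \eqref{ident} and \eqref{lat:U}, for any $V$-valued $Y$,
\[
|[\sD_i,\sD_j]Y|\le C|F^n_{ij}|\,|T_jT_iY|,\qquad |[\sD_0,\sD_j]Y|\le C|E^n_j|\,|T_jY| .
\]
Moreover $\sD_0^*=-\sD_0$ and $[\sD_\alpha,\sD_j^*]=-T_j^{-1}[\sD_\alpha,\sD_j]T_j^{-1}$. Thus \eqref{EF} and H\"older's inequality give
\begin{equation}\label{comm}
\|[\sD_\alpha,\sD_\beta]Y\|_2\le C\|Y\|_\infty,\qquad \|[\sD_\beta,\sD_\alpha^*]Y\|_{4/3}\le C\|Y\|_4 .
\end{equation}

Finally, for each pair $\alpha,\beta$ we have the Bochner identity
\[
(\sD_\alpha^*\sD_\alpha\Phi,\sD_\beta^*\sD_\beta\Phi)=\|\sD_\beta\sD_\alpha\Phi\|_2^2+\big(\sD_\beta\sD_\alpha\Phi,[\sD_\alpha,\sD_\beta]\Phi\big)+\big([\sD_\beta,\sD_\alpha^*]\sD_\alpha\Phi,\sD_\beta\Phi\big).
\]
We sum over $\alpha$ and $\beta$ and use \eqref{comm}, then \eqref{GN}, to find
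\[
X^2\le\|\mathsf{L}\Phi\|_2^2+CX\|\Phi\|_\infty+C\sum_\alpha\|\sD_\alpha\Phi\|_4^2\le\frac C\delta+CX .
\]
Hence $X\le C_\delta$, and \eqref{second} follows from \eqref{GN}.
\end{proof}

\begin{proposition}\label{prop:test}
For each $\delta$ there are a subsequence and a function $\Phi_\delta$, with $|\Phi_\delta|\le|a|$, such that
\begin{equation}\label{strong}
\Phi^n_\delta\to\Phi_\delta\quad\text{and}\quad\sD_\alpha\Phi^n_\delta\to D_\alpha\Phi_\delta\qquad\text{strongly in }L^2(\Omega).
\end{equation}
These strong limits are unchanged if a fixed number of shifts $T_i^{\pm1}$ is applied to $\Phi^n_\delta$ or to $\sD_\alpha\Phi^n_\delta$. As $\delta\to0$,
\begin{equation}\label{delta}
\Phi_\delta\to a\ \text{ strongly},\qquad D_\alpha\Phi_\delta\wto D_\alpha a\ \text{ and }\ \mr D_i\Phi_\delta\wto\mr D_ia\ \text{ weakly in }L^2(\Omega).
\end{equation}
\end{proposition}

\begin{proof}
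By \eqref{split} and \eqref{first}, $\pt\Phi^n_\delta$ and $\partial^h_i\Phi^n_\delta$ are bounded in $L^2_\loc$. Lemma \ref{lem:step} shows that $\Phi_\delta^n$ is relatively compact in $L^2_\loc$.

Let $W^n=\sD_\alpha\Phi_\delta^n$. By \eqref{second}, $W^n$ is bounded in $L^4$ and $\sD_\beta W^n$ is bounded in $L^2$. By \eqref{split}, $\pt W^n$ and $\partial_i^hW^n$ are then bounded in $L^{4/3}_\loc$. So $W^n$ is relatively compact in $L^{4/3}_\loc$, and in $L^2_\loc$ by interpolation with the $L^4$ bound. Its limit is identified by \eqref{distr}. The assertion about shifts follows from $\|T_i^{\pm1}Y-Y\|_2=h\|\sD_iY\|_2$ and Lemma \ref{lem:bochner}.

The bounds \eqref{first} pass to the limit. Therefore $\Phi_\delta\to a$ in $L^2(\Omega)$, and $D_\alpha\Phi_\delta$ is bounded in $L^2(\Omega)$ uniformly in $\delta$. As $\Phi_\delta$ is uniformly bounded, the terms of order zero in $D_i\Phi_\delta$ and $\mr D_i\Phi_\delta$ converge strongly in $L^2(\Omega)$. The derivatives $\partial_\alpha\Phi_\delta$ are thus bounded in $L^2(\Omega)$ and converge weakly to zero. This proves \eqref{delta}.
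\end{proof}

We shall always let $n\to\infty$ first and $\delta\to0$ afterwards. In the second limit the fields are fixed functions in $L^2_\loc$, so the weak convergence in \eqref{delta} is enough. The dependence of the subsequence on $\delta$ is harmless, because $A$, $E$ and $F$ have already been chosen.

Let $\chi\in C_c^\infty(\Omega)$ be scalar. The product rule
\[
\sD_i(\chi\Phi)=\chi(\cdot+he_i)\sD_i\Phi+(\partial_i^h\chi)\Phi
\]
shows that \eqref{strong} and \eqref{delta} also hold for $\chi\Phi^n_\delta$, $\chi\Phi_\delta$ and $\chi a$. Likewise $\sD_i^*(\chi\Phi^n_\delta)\to-D_i(\chi\Phi_\delta)$ strongly in $L^2(\Omega)$.

\begin{lemma}\label{lem:curv}
The weak limit $F$ is the curvature $B$ of $A$, given by \eqref{curv}, and $B^n\wto B$ in $L^2_\loc$. Moreover, the Bianchi identity
\begin{equation}\label{bianchi}
D_kB_{ij}+D_iB_{jk}+D_jB_{ki}=0
\end{equation}
holds in the sense of distributions.
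\end{lemma}

\begin{proof}
Take $V=\R^N$. By \eqref{ident}, $[\sD_i,\sD_j]=F^n_{ij}T_jT_i$. Apply this identity to $\Phi^n_\delta$. By \eqref{strong} and \eqref{distr}, the limit as $n\to\infty$ is
\[
D_i(D_j\Phi_\delta)-D_j(D_i\Phi_\delta)=F_{ij}\Phi_\delta\qquad\text{in }\mathcal{D}'(\Omega).
\]
Letting $\delta\to0$ gives $D_i(A_ja)-D_j(A_ia)=F_{ij}a$. Since $a$ and $\Omega$ are arbitrary, this is \eqref{curv}. In particular $F$ takes values in $\g$, and $B^n=\pi F^n\wto F$.

For \eqref{bianchi}, let $\widetilde\Phi^n_\delta$ be the function associated with a second vector $b\in\R^N$. The Jacobi identity for the operators $\sD_i,\sD_j,\sD_k$, summed over cyclic permutations, gives
\[
\sum_{\rm cyc}\int_0^T\Big[\big(F^n_{ij}T_jT_i\Phi^n_\delta,\sD_k^*(\chi\widetilde\Phi^n_\delta)\big)-\big(F^n_{ij}T_jT_i\sD_k\Phi^n_\delta,\chi\widetilde\Phi^n_\delta\big)\Big]\dd t=0 .
\]
In each term $F^n_{ij}$ is multiplied by a product that converges strongly in $L^2$. Letting $n\to\infty$ and then $\delta\to0$, we obtain
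\[
\sum_{\rm cyc}\int_\Omega\big(\ip{B_{ij}a,\,b\,\partial_k\chi+\chi A_kb}+\chi\ip{B_{ij}A_ka,b}\big)=0 .
\]
Since $A_k^T=-A_k$, this is \eqref{bianchi}.
\end{proof}

\subsection{Convergence of the particle density and of its moments}

Let $\phi$ be smooth with compact support. From
\[
(U_i^n)^{-1}qU_i^n=q-h[A_i^n,q]+O(h^2|A_i^n|^2)
\]
and Taylor's formula we obtain
\begin{equation}\label{taylor}
|\sD_i\phi|\le C(1+|A_i^n|),\qquad \sD_i\phi=\partial_i\phi-\ip{[A_i^n,q],\nabla_q\phi}+O\big(h(1+|A^n_i|^2)\big).
\end{equation}
The same formulas hold for $-\sD_i^*\phi$, with $A_i^n$ evaluated at $x-he_i$.

\begin{lemma}\label{lem:f}
Along a subsequence, $f^n(t)\to f(t)$ weak* in $L^\infty$ for every $t\ge0$. The limit is weak* continuous in $t$ and satisfies $\int f(t)=\int\mr f$. Furthermore:
\begin{enumerate}[\rm(i)]
\item $\rho^n\wto\rho$ and $J^n\wto j$ in $L^{1+1/d}_\loc$, where $\rho$ and $j$ are the moments of $f$;
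\item for every continuous $\phi(t,x,p,q)$ with compact support,
\[
\int f^n\phi\dd p\dd q\to\int f\phi\dd p\dd q\qquad\text{strongly in }L^2((0,\infty)\times\R^d).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{lat:weak}, \eqref{bounds} and \eqref{taylor}, the functions $t\mapsto\int f^n\phi$ are uniformly Lipschitz on bounded intervals. The Arzel\`a--Ascoli theorem gives the weak* convergence and the continuity of $f$.

The energy bound gives $\int_{|p|>R}f^n\le C/R$. Applying \eqref{lat:weak} to a cutoff in $x$ alone gives
\[
\int_{|x|>2R}f^n(t)\le\int_{|x|>R}f^n(0)+\frac{Ct}R .
\]
Hence the conservation of mass passes to the limit. The first of these bounds and \eqref{bounds} also show that $\rho^n\wto\rho$ and $j^n\wto j$. Since $J^n_i=M_ij^n_i-\frac12(T_i-1)\rho^n$, assertion (i) follows from \eqref{shift}.

Assertion (ii) is a lattice version of the velocity averaging lemma of \cite{DL}. As $f^n$ is bounded, it suffices by density to treat $\phi=\chi(t,x)\psi_1(p)\psi_2(q)$, with smooth factors of compact support and $\chi$ supported in $t>0$. Let $g=\chi\int f^n\psi_2\dd q$, and let $\tau_i$ be the ordinary shift by $he_i$. The invariance of $\mathrm{d}q$ gives
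\[
\int(T_i^{\pm1}f^n-\tau_i^{\pm1}f^n)\psi_2\dd q=O\big(h|A_i^n|+h|\tau_i^{-1}A_i^n|\big).
\]
Thus \eqref{lat:f} implies
\[
\pt g-\frac1{2h}\sum_i\big[(1-v_i)(\tau_i-1)+(1+v_i)(\tau_i^{-1}-1)\big]g=r_0+\nabla_p\cdot r_1 .
\]
The functions $g,r_0,r_1$ are bounded in $L^2(\R\times h\Z^d\times\mathcal{B})$, where $\mathcal{B}$ is a ball containing the support of $\psi_1$.

Take the Fourier transform in $(t,x)$, with dual variables $(\omega,\xi)$, where $|\xi_i|\le\pi/h$. The operator on the left becomes multiplication by
\[
\ell=\gamma+\mathrm{i}(\omega+v\cdot\eta),\qquad \eta_i=\frac{\sin h\xi_i}h,\qquad \gamma=\sum_i\frac{1-\cos h\xi_i}h\ge0 .
\]
Put $\lambda=|\omega|+|\eta|+\gamma$, so that $\lambda\ge c(|\omega|+|\xi|)$. For $s>0$ and $k=1,2$ we claim that
\[
\int_{\mathcal{B}}|\ell+s|^{-2k}\dd p\le Cs^{1-2k}\lambda^{-1}.
\]
If $|\eta|\ge\lambda/4$, this follows by changing variables from $p$ to $v$ and integrating first in the direction of $\eta$. Otherwise $|\ell+s|\ge\max(s,\lambda/4)$, which also gives the claim.

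Now write $(\ell+s)\hat g=s\hat g+\hat r_0+\nabla_p\cdot\hat r_1$, multiply by $\psi_1/(\ell+s)$ and integrate by parts in $p$. Since $|\nabla_p\ell|\le\lambda$, we get
\[
\Big|\int\hat g\psi_1\dd p\Big|\le C\Big(\frac s\lambda\Big)^{1/2}\Big(1+\frac1s+\frac\lambda{s^2}\Big)\|(\hat g,\hat r_0,\hat r_1)\|_{L^2(\mathcal{B})} .
\]
For $\lambda\ge1$ choose $s=\lambda^{1/2}$; the factor in front of the norm is then at most $C\lambda^{-1/4}$. By Plancherel's theorem, $m=\int g\psi_1\dd p$ satisfies $\|m(\cdot+z)-m\|_2\le C|z|^{1/4}$ for all $z\in\R\times h\Z^d$. Lemma \ref{lem:step} now gives (ii).
\end{proof}

\subsection{The limit is a weak solution}

\begin{definition}\label{def:weak}
A triple $(f,A,E)$ is a \emph{global weak solution} of \eqref{VYM} with data $(\mr f,\mr A,\mr E)$ if the following hold.
\begin{enumerate}[(a)]
\item $A\in C([0,\infty);L^2_\loc)$. The field $E$ and the curvature $B$ of $A$ are bounded and weakly continuous in time with values in $L^2$. The density $f$ is weak* continuous in time, and $0\le f\le\|\mr f\|_\infty$. At $t=0$ the triple equals the data.
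\item Equations \eqref{AE}, \eqref{ampere}, \eqref{gauss} and \eqref{bianchi} hold in $\mathcal{D}'((0,\infty)\times\R^d)$.
\item For every smooth $\phi(t,x,p,q)$ with compact support and every $t\ge0$,
\begin{equation}\label{weakf}
\int f(t)\phi(t)-\int\mr f\phi(0)=\int_0^t\!\!\int f\,\mathcal{L}\phi .
\end{equation}
\item For every $t\ge0$ we have $\cH(t)\le\mr\cH$ and $\int f(t)=\int\mr f$.
\end{enumerate}
\end{definition}

All products in (b) and (c) are locally integrable by (a) and (d).

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $G$ be a compact Lie group, and let the data satisfy {\rm(H1)--(H3)}. Then \eqref{VYM} has a global weak solution in the sense of Definition \ref{def:weak}.
\end{theorem}

\begin{proof}
Let $(f,A,E)$ be the limit constructed above. Equations \eqref{AE} and \eqref{bianchi} are given by \eqref{Alim} and Lemma \ref{lem:curv}. For the remaining field equations take $V=\g$, $a\in\g$ and $\chi\in C_c^\infty(\Omega)$. Put $\Psi^n=\chi\Phi^n_\delta$ and $\Psi_\delta=\chi\Phi_\delta$. The functions $\Psi^n$ are uniformly bounded, so they converge to $\Psi_\delta$ in $L^r$ for every $r<\infty$.

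\smallskip
\emph{Amp\`ere's law.} Testing \eqref{lat:E} with $\Psi^n$ gives
\[
\int_0^T\Big[(E_i^n,\pt\Psi^n)-\sum_j(B^n_{ij},\sD_j\Psi^n)-(J_i^n,\Psi^n)\Big]\dd t=0 .
\]
By Proposition \ref{prop:test} and Lemmas \ref{lem:curv} and \ref{lem:f}, each term pairs a weakly convergent sequence with a strongly convergent one. Hence
\[
\int_\Omega\Big[\ip{E_i,\pt\Psi_\delta}-\sum_j\ip{B_{ij},D_j\Psi_\delta}-\ip{j_i,\Psi_\delta}\Big]=0 .
\]
By \eqref{delta}, and by dominated convergence in the last term, the same identity holds with $\chi a$ in place of $\Psi_\delta$. This is \eqref{ampere}.

\smallskip
\emph{The Gauss law.} Since $\cC^n$ does not depend on time,
\[
\int_0^T\Big[\sum_i(E^n_i,\sD_i\Psi^n)+(\rho^n,\Psi^n)\Big]\dd t=\int_0^T\Big[\sum_i(E^n_i(0),\mr\sD_i\Psi^n)+(\rho^n(0),\Psi^n)\Big]\dd t .
\]
The left-hand side converges as before. On the right, $E^n(0)\to\mr E$ in $L^2$ and $\rho^n(0)\to\mr\rho$ in $L^1$, by \eqref{data}. The sequence $\mr\sD_i\Psi^n$ is bounded in $L^2$ by \eqref{split}, and it converges weakly to $\mr D_i\Psi_\delta$ by \eqref{distr}. Letting $n\to\infty$ and then $\delta\to0$, we obtain
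\[
\int_\Omega\Big[\sum_i\ip{E_i,D_i(\chi a)}+\ip{\rho,\chi a}\Big]=\int_\Omega\Big[\sum_i\ip{\mr E_i,\mr D_i(\chi a)}+\ip{\mr\rho,\chi a}\Big].
\]
The right-hand side is zero by (H3). This is \eqref{gauss}.

\smallskip
\emph{The Vlasov equation.} Integrate \eqref{lat:weak} over $[0,t]$ and insert \eqref{taylor}. The remainders contribute $O(h_n)$, since $f^n$ is bounded and $A^n$ is bounded in $L^2_\loc$. Each nonlinear term that remains is the product of a component of $A^n$, $A^n(\cdot-he_i)$, $M_i^*E_i^n$ or $B^n$ with an average of $f^n$ in $(p,q)$. The first factor converges weakly in $L^2_\loc$, by \eqref{shift} and Lemma \ref{lem:curv}. The second converges strongly, by Lemma \ref{lem:f}(ii). The limit is \eqref{weakf}.

\smallskip
\emph{Continuity in time.} Testing \eqref{lat:E} with the time-independent function $\chi(x)a$ shows that $t\mapsto(E^n_i(t),\chi a)$ is uniformly Lipschitz on bounded intervals. So $E$ has a weakly continuous representative, with $E(0)=\mr E$. By \eqref{Alim} we have $A\in C([0,\infty);L^2_\loc)$. Its curvature is therefore continuous in time as a distribution. It is also essentially bounded in $L^2$, by Lemma \ref{lem:curv} and \eqref{bounds}, and hence it is weakly continuous in $L^2$. The statements about $f$ are contained in \eqref{bounds} and Lemma \ref{lem:f}.

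\smallskip
\emph{The energy inequality.} By \eqref{bounds} and weak lower semicontinuity, $\int_I\cH\dd t\le|I|\,\mr\cH$ for every bounded interval $I\subset[0,\infty)$. Hence $\cH(t)\le\mr\cH$ for almost every $t$. By the weak continuity in time, this extends to every $t$.
\end{proof}

\subsection{Further properties and a further application}

The next proposition uses only Definition \ref{def:weak}. Its second part follows the relative energy argument of Struwe \cite{StruweU} for wave maps.

\begin{proposition}\label{prop:ws}
Let $(f,A,E)$ be a global weak solution.
\begin{enumerate}[\rm(a)]
\item As $t\to0$, $E(t)\to\mr E$ and $B(t)\to\mr B$ strongly in $L^2$.
\item Let $\mr f=0$. Suppose that $\bar A\in C^2([0,T];H^s)$, with $s>d/2+1$, solves the Yang--Mills equations in the temporal gauge with the same data. Then $A=\bar A$ on $[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
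(a) Each of the three terms in $\cH$ is lower semicontinuous at $t=0$, and their sum is at most $\mr\cH$. So each of them is continuous at $t=0$. Weak convergence and convergence of the norms give the claim.

(b) Here $f=0$ and $A\in C([0,T];L^2)$. Differentiating \eqref{curv} in time gives $\pt B_{ij}=D_jE_i-D_iE_j$. By density, this equation and \eqref{ampere} may be tested with $\bar B$ and $\bar E$, which belong to $C^1([0,T];H^{s-1})$ and are bounded. Let $w=A-\bar A$ and
\[
\Gamma=\sum_i(E_i,\bar E_i)+\frac12\sum_{i,j}(B_{ij},\bar B_{ij}),
\]
with inner products in $L^2(\R^d)$. In $\Gamma'$ the terms that contain derivatives cancel, and what is left is
\begin{align*}
\Gamma'&=-\sum_{i,j}\Big[(B_{ij},[w_j,\bar E_i])+(E_i,[w_j,\bar B_{ij}])\Big]\\
&=-\sum_{i,j}\Big[(B_{ij}-\bar B_{ij},[w_j,\bar E_i])+(E_i-\bar E_i,[w_j,\bar B_{ij}])\Big].
\end{align*}
The second equality holds because $[w_j,\cdot\,]$ is skew-symmetric.

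Let $\mathcal{E}=\frac12\sum_i\|E_i-\bar E_i\|_2^2+\frac14\sum_{i,j}\|B_{ij}-\bar B_{ij}\|_2^2$. The energy of $\bar A$ is constant and $\cH(t)\le\mr\cH$, so $\mathcal{E}(t)\le\Gamma(0)-\Gamma(t)$. Also $\|w(t)\|_2\le C\int_0^t\mathcal{E}^{1/2}$. Therefore
\[
\mathcal{E}(t)\le C\Big(\int_0^t\mathcal{E}^{1/2}\Big)^2\le CT\int_0^t\mathcal{E},
\]
and Gronwall's inequality gives $\mathcal{E}=0$ and $w=0$.
\end{proof}

Since Section \ref{ss:field} did not use the equation for $E$, it also applies to the gradient flow of the magnetic energy.

\begin{theorem}\label{thm:heat}
Let $d\ge2$ and let $\mr A$ satisfy {\rm(H1)}. There is $A\in C([0,\infty);L^2_\loc)$ with $A(0)=\mr A$ that solves $\pt A_i=\sum_jD_jB_{ji}$ in the sense of distributions and satisfies, for every $t\ge0$,
\[
\frac14\sum_{i,j}\|B_{ij}(t)\|_2^2+\int_0^t\sum_i\|\pt A_i\|_2^2\dd s\le\frac14\sum_{i,j}\|\mr B_{ij}\|_2^2 .
\]
\end{theorem}

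\begin{proof}
Take $U^n(0)$ as in \eqref{data}, and solve \eqref{lat:U} with $E_i^n:=-\sum_j\sD_j^*B^n_{ij}$. This is an ordinary differential equation on a compact manifold, so it has a global solution. By \eqref{mag},
\[
\ddt\,\frac14\sum_{i,j}\|F^n_{ij}\|_2^2=-\sum_i\|E_i^n\|_2^2,
\]
which gives \eqref{EF}. Test the definition of $E^n_i$ with $\chi\Phi^n_\delta$, and let $n\to\infty$ and then $\delta\to0$. Proposition \ref{prop:test} and Lemma \ref{lem:curv} give $E_i=\sum_jD_jB_{ij}$. Together with \eqref{Alim}, this is the flow equation. The energy inequality follows as in the last two steps of the proof of Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{\bf Compactness for step functions}

\begin{lemma}\label{lem:step}
Let $h_n\to0$ and $1\le r<\infty$. Let $m_n(t,x)$ be bounded in $L^r_\loc$ and constant in $x$ on the cells of $h_n\Z^d$. Suppose that, for some $\theta>0$ and every compact set $\mathcal{Q}$,
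\[
\|m_n(\cdot+z)-m_n\|_{L^r(\mathcal{Q})}\le C_{\mathcal{Q}}|z|^\theta\qquad\text{for all small }z\in\R\times h_n\Z^d .
\]
Then $(m_n)$ is relatively compact in $L^r_\loc$. The hypothesis holds with $\theta=1$ if $\pt m_n$ and the difference quotients $\partial_i^{h_n}m_n$ are bounded in $L^r_\loc$.
\end{lemma}

\begin{proof}
For a general $z$, the value of $m_n(\cdot+z)$ at each point equals that of one of the $2^d$ translates $m_n(\cdot+z')$ with $z'\in\R\times h_n\Z^d$ adjacent to $z$. So the estimate holds for all small $z$, with $|z|+h_n$ in place of $|z|$. Since $h_n\to0$, and each single $m_n$ is continuous under translations, the Kolmogorov--Riesz theorem applies. The last assertion follows by writing the difference as a telescoping sum.
\end{proof}

\end{document}
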